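\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\d}{\partial}
\newcommand{\sgn}{\operatorname{sgn}}

\title{A real analytic, volume-preserving counterexample\\ to the Seifert conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct on every 3-manifold a real analytic, volume-preserving vector
field that has neither zeros nor closed trajectories. We also construct a real
analytic 3-sphere in symplectic $\R^4$ without closed characteristics. The main
ingredient is an area-preserving, piecewise polynomial map of the plane with an
isolated invariant set that contains no periodic point. The map belongs to an
explicit three-parameter family and is found by Fibonacci renormalization. A
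second ingredient is an analytic Dehn-twisted plug.
\end{abstract}

\begin{theorem}\label{thmain}
Let $M$ be a real analytic 3-manifold without boundary, and let $\mu$ be a real
analytic volume form on $M$ (a density, if $M$ is not orientable). Then $\mu$ is
preserved by a real analytic vector field that has neither zeros nor closed
trajectories.
\end{theorem}

Seifert asked whether a non-vanishing vector field on $S^3$ must have a closed
trajectory. Without an invariant volume, there are counterexamples of class
$C^1$ by Schweitzer \cite{Schweitzer}, of class $C^2$ by Harrison
\cite{Harrison}, and of class $C^\infty$ by K.~Kuperberg \cite{K}. The last of
these can be made real analytic \cite{KK}. G.~Kuperberg \cite{GK} obtained
volume-preserving counterexamples of class $C^1$ on all 3-manifolds. Ginzburg and
G\"urel \cite{GG} later found a $C^2$ hypersurface in $\R^4$ without closed
characteristics. These two constructions are the closest predecessors of ours.
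Both contain a Denjoy flow on a torus, which limits their smoothness. In the
analytic category, \cite{GK} left open even the existence, on every 3-manifold,
of a volume-preserving flow with discrete closed trajectories and no fixed points.

Our method also settles the Hamiltonian form of the question in the analytic
category.

\begin{theorem}\label{thham}
For every $n\ge2$ there is a proper real analytic function on the standard
symplectic $\R^{2n}$ with a regular level that is diffeomorphic to $S^{2n-1}$ and
carries no closed trajectory of the Hamiltonian flow.
\end{theorem}

The essential case is $n=2$. For $n\ge3$, smooth examples are due to Ginzburg,
Herman and Kerman \cite{Ginzburg,Herman,Kerman}, and we only have to check that a
plug of the known kind is compatible with analyticity. By contrast, Reeb flows on
closed 3-manifolds always have closed trajectories \cite{Hofer,Taubes}, and so do
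almost all regular levels of a proper Hamiltonian on $\R^{2n}$ \cite{HZ}.

An analytic map cannot be built by a sequence of localized corrections. We
instead write down a map with three parameters and show that one choice of the
parameters excludes all periods at once (Theorem~\ref{thmap}). The mechanism is
an area-preserving counterpart of the decay of geometry that Lyubich and Milnor
\cite{LM} discovered for the Fibonacci unimodal map. The invariant set of our map
disappears under arbitrarily small changes of the parameters. This forces an
isolating block of its suspension to be a product, and so the block yields an
untwisted plug.

\section{Preliminaries}\label{sprelim}

Smooth means $C^\infty$, analytic means real analytic, and foliations are
oriented and 1-dimensional. We may assume that $M$ is connected. We use two
consequences of the work of Grauert \cite{Grauert} and Cartan \cite{Cartan}.
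First, smooth maps and forms on analytic manifolds can be approximated by
analytic ones in the strong $C^\infty$ topology. Second, de~Rham cohomology can
be computed with analytic forms. The standard symplectic form on a Euclidean
space is denoted $\Omega_0$.

\subsection{Transversely analytic foliations}

In this paper, a \emph{transversely analytic} foliation of a smooth
$(2d+1)$-manifold is one given by an open cover and smooth submersions
$f_i:U_i\to\R^{2d}$ with the following property. Locally on overlaps,
$f_i=\gamma_{ij}\circ f_j$, where $\gamma_{ij}$ is analytic and
$\gamma_{ij}^*\Omega_0=\pm\Omega_0$. The forms $f_i^*\Omega_0$ define the
\emph{flux form} $\omega$, up to sign. The sign is only needed for non-orientable
3-manifolds. A closed analytic 2-form of maximal rank defines such a foliation, by
the analytic Darboux theorem.

The next lemma lets us cut and paste with smooth maps. Its proof uses
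Haefliger's graph construction \cite{Haefliger}. The Morrey--Grauert theorem
plays a similar role in \cite{KK}.

\begin{lemma}\label{lstraight}
For a transversely analytic foliation of a closed analytic manifold $M$, there is
a smooth diffeomorphism $\phi$ of $M$ such that every $f_i\circ\phi$ is analytic.
\end{lemma}

\begin{proof}
Choose a Riemannian metric. Let $\pi:E\to M$ be an open disk bundle in the normal
bundle of the foliation, so thin that $\exp:E\to M$ immerses each fiber
transversely to the leaves. The maps
$$(\pi,f_i\circ\exp):\exp^{-1}(U_i)\to M\times\R^{2d}$$
are local diffeomorphisms, and they differ by the analytic maps
$\mathrm{id}\times\gamma_{ij}$. They therefore give $E$ an analytic structure in
which each $f_i\circ\exp$ is analytic. Approximate the zero section by an
analytic map $s:M\to E$. Then $\phi=\exp\circ s$ is $C^1$-close to the identity,
so it is a diffeomorphism.
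\end{proof}

In dimension 3, the equation $\iota_{\vec v}\mu=\pm\phi^*\omega$ then defines a
non-vanishing, analytic, divergenceless vector field, the sign being fixed by the
orientation of the leaves. For closed $M$, Theorem~\ref{thmain} is thus reduced
to finding a transversely analytic foliation without closed leaves.

We also need a standard approximation; compare \cite{KL}.

\begin{lemma}\label{lapprox}
Let $(W,\Omega)$ be an analytic symplectic $2d$-manifold, and let
$j:W\to\R^{2d}$ be smooth with $j^*\Omega_0=\Omega$. On a neighborhood of any
compact set, $j$ is a $C^\infty$ limit of analytic maps with the same property.
\end{lemma}

\begin{proof}
Let $\vartheta_0$ be a linear primitive of $\Omega_0$. By the analytic de~Rham
theorem, $j^*\vartheta_0=\vartheta+dS$ with $\vartheta$ analytic and $S$ smooth.
Choose analytic $j_1$ and $S_1$ close to $j$ and $S$. The form
$\zeta=j_1^*\vartheta_0-\vartheta-dS_1$ is analytic and small, and
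$j_1^*\Omega_0=\Omega+d\zeta$. Following Moser \cite{Moser}, define $Z_t$ by
$\iota_{Z_t}(\Omega+t\,d\zeta)=-\zeta$. Near the compact set its time-one map
$\psi$ is defined, analytic and close to the identity, and
$(j_1\circ\psi)^*\Omega_0=\Omega$.
\end{proof}

\subsection{Non-compact 3-manifolds}

If $M$ is not compact, Theorem~\ref{thmain} needs no dynamics. Such an $M$ is
homotopy equivalent to a 2-complex, so $w_1(M)$ is induced by a map to
$\R P^2\times\R$. Rank 3 bundles over a 2-complex are classified by $w_1$ and
$w_2$, and $w_2=w_1^2$ for every 3-manifold. Hence this map is covered by a
fiberwise isomorphism of tangent bundles. By Phillips' theorem \cite{Phillips},
a map from an open manifold with this property is homotopic to a local
diffeomorphism. We take the local diffeomorphism to be analytic and pull back the
foliation by lines $\{q\}\times\R$, together with the area density of $\R P^2$.
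No leaf is closed, because the $\R$ coordinate increases along leaves. From now
on $M$ is closed.

\section{Plugs}\label{splugs}

We adapt the terminology of \cite{KK,GK}. Let $F$ be a compact domain with smooth
boundary in an analytic symplectic manifold, and give $F\times I$ its vertical,
transversely analytic foliation. A \emph{plug} with base $F$ is a compact manifold
with corners $P$, with a transversely analytic foliation, such that:
\begin{itemize}
\item[(i)] A neighborhood of $\d P$ is identified with a neighborhood of
$\d(F\times I)$, together with its foliation and transverse structure.
\item[(ii)] A leaf that enters at $(q,0)$ either exits at $(q,1)$ or never exits.
The points $q$ of the second kind form the \emph{stopped set}, which is required
to be non-empty.
\end{itemize}
The plug is \emph{untwisted} if the identification extends to a diffeomorphism
$P\cong F\times I$.

Suppose that $F$ is embedded in a manifold with a transversely analytic
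foliation. Suppose that the embedding is transverse to the leaves, and is
analytic and symplectic in the transverse charts. We \emph{insert} the plug by
thickening $F$ along the leaves and replacing $F\times I$ by $P$. The new
foliation is transversely analytic. By (ii), each of its closed leaves either lies
in $P$ or comes from an old closed leaf that misses the stopped set. Before
inserting a plug, we are free to multiply its flux form by a small constant.

We will meet a base of unknown genus. It is handled by a symplectic version of
Schweitzer's bridge immersion; related constructions appear in \cite{GG,Guth}.
We give $\R^2$, with coordinates $(\tau,e)$, the form $de\wedge d\tau$.

\begin{lemma}\label{lbridge}
Let $F$ be a compact domain in a connected, non-compact analytic surface with an
analytic area form, and let $L>0$. There is a smooth symplectic embedding
$J:F\times[-L,L]^2\to\R^2\times\R^2$ of the form
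$$J(q,\tau,e)=(j_e(q),\ \tau+\phi(q),\ e),$$
where $j_0$ is an analytic, area-preserving immersion.
\end{lemma}

\begin{proof}
Let $F'$ be a compact, connected subsurface with $F$ in its interior. Since
$\d F'\ne\emptyset$, it is a ribbon neighborhood of a graph with at least one
edge. Immerse the graph in the plane, respecting the cyclic orders at the
vertices, so that every crossing consists of a horizontal and a vertical segment.
After a large dilation, the crossings are the centers of disjoint squares of side
$2R$ that meet no other part of the graph. Thicken the graph to an immersed ribbon
of width less than 1 with the same area as $F'$. By Moser's theorem, this gives an
area-preserving immersion $j_0$ of $F'$.

On the horizontal strip in each square, use coordinates $(a,b)$ centered at the
crossing. Since $R$ is large, there is a function $\phi(a)$ supported in $(-R,R)$
with $|\phi'|\le1/L$ and with $\phi=3L$ for $|a|\le1$. Put
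$j_e(a,b)=(a,b+e\phi'(a))$ on the strip, and put $\phi=0$ and $j_e=j_0$ elsewhere.
The map $J$ is symplectic because
$$da\wedge d(b+e\phi')+de\wedge d(\tau+\phi)=da\wedge db+de\wedge d\tau.$$
It is injective because the horizontal strip stays in its square, and is raised
by $3L$ where it crosses the vertical strip.

Finally, Lemma~\ref{lapprox} approximates $j_0$ near $F$ by an analytic,
area-preserving map. The approximation equals $j_0\circ\psi$ for an
area-preserving embedding $\psi$ close to the inclusion. Replace $J$ by
$J\circ(\psi\times\mathrm{id})$.
\end{proof}

\section{Isolated closed trajectories}\label{sdiscrete}

G.~Kuperberg \cite{GK} reaches arbitrary 3-manifolds by means of a plug whose
insertion performs a Dehn surgery. His plug uses flat functions. Here is an
analytic replacement.

\begin{lemma}\label{ldehn}
There is a plug with two closed leaves whose base is an annulus and whose
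insertion performs an integral Dehn surgery along the core of the annulus.
\end{lemma}

\begin{proof}
Let $f(r,z)=r(r^2+z^2)$, and let $C$ be the solid torus of points $(r,z,\theta)$
with $|z|\le1$, $|f|\le2$ and $\theta\in\R/2\pi\Z$. For a constant $\kappa$, the
vector field
$$\vec V_\kappa=-f_z\frac{\d}{\d r}+f_r\frac{\d}{\d z}
+(1+\kappa r)\frac{\d}{\d\theta}$$
spans the kernel of the closed analytic form
$d\theta\wedge df+(1+\kappa r)\,dr\wedge dz$. It preserves $f$, and its $z$
component is $3r^2+z^2$. Thus the only closed leaf is $r=z=0$, and the leaves that
enter with $r=0$ are stopped. A leaf that enters at $(r,-1,\theta)$ with $r\ne0$
exits at $(r,1,\theta+\Theta_\kappa(r))$, where $\Theta_\kappa(r)\in\R$ is its
total winding.

The motion in the $(r,z)$ plane does not depend on $\kappa$. Its polar angle has
derivative $(rf_r+zf_z)/(r^2+z^2)=3r$. Therefore $\Theta_3-\Theta_0$ is the change
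in polar angle from $(r,-1)$ to $(r,1)$:
$$\Theta_3(r)-\Theta_0(r)=\pi\sgn r-2\arctan r.$$
Glue the top of $(C,\vec V_3)$ to the top of $(C,-\vec V_0)$ by
$$(r,\theta)\mapsto(r,\ \theta+\pi+2\arctan r).$$
This map is analytic and preserves $d\theta\wedge df$. In the resulting solid
torus $P$, a leaf has total winding $2\pi$ if $r>0$ and $0$ if $r<0$. So $P$ is a
plug, and its base $F$ is the bottom of $C$.

Let $l$ be a $\theta$-circle, and let $c$ be the meridian $\theta=0$ of
$\d(F\times I)$. The two vertical sides of $c$ wind by amounts that differ by
$2\pi$, so $c$ is homologous to $\pm l$ in $P$. Hence the meridian of $P$ is
$c\mp l$, which meets $c$ once.
\end{proof}

\begin{lemma}\label{lfinite}
Every closed 3-manifold has a transversely analytic foliation with finitely many
closed leaves.
\end{lemma}

\begin{proof}
We follow \cite{GK}. If $M$ is orientable, start with a linear foliation of $T^3$
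without closed leaves. Otherwise start with the suspension of an irrational
rotation of $\R P^2$, which has one closed leaf. By the Lickorish--Wallace theorem
and its non-orientable version \cite{Lickorish}, $M$ is obtained from the starting
manifold by integral surgery on a link whose components have solid torus
neighborhoods.

After an isotopy the link is nowhere tangent to the foliation, which then frames
it. A small curl changes this framing by $+1$ or $-1$, as we please. We may
therefore arrange that the surgery of Lemma~\ref{ldehn} is the required one on
each component. Make the link analytic, and extend each component to an analytic
annulus transverse to the leaves. Near the core of the annulus, the flux form is
$d\theta\wedge dt$ in suitable analytic coordinates; one obtains $t$ by integrating
its density across the annulus. So a thin annulus is isomorphic to the base of the
rescaled plug, and we insert one copy of the plug along each component.
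\end{proof}

\section{No closed trajectories}\label{snone}

\subsection{A piecewise polynomial map}

We use two symbols, $A$ and $B$. Given positive numbers $p_A,p_B$ and a
\emph{parameter} $\lambda=(\alpha,\beta,\gamma)$, put
\begin{equation}\label{eparam}
u_A=1+\alpha,\qquad u_B=\alpha,\qquad v_A=(\beta-1)p_A,\qquad v_B=(\gamma+1)p_B.
\end{equation}
The parameter is \emph{admissible} if it lies in the box
$$\Lambda=[-0.01,0.01]\times[-0.04,0.04]\times[-0.04,0.04].$$
For each symbol $\sigma$, define a map $(x,w)\mapsto(x',w')$ by
$$y=\frac{u_\sigma+w-x^2}{p_\sigma},\qquad w'=u_\sigma+p_\sigma y,\qquad
x'=x+\frac{y^2-2v_\sigma}{p_\sigma}$$
on the closed disk $D_\sigma=\{(x,w):|x|\le2,\ |y|\le2\}$. It is a composition of
two quadratic shears, so it preserves area and orientation. If $p_A$ and $p_B$ are
small, then the two disks are disjoint and so are their images, because
$u_A-u_B=1$. We obtain an embedding $T_\lambda$ of $D=D_A\cup D_B$ in the plane.
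Let $K_\lambda$ be the compact set of points whose forward and backward iterates
are all defined and lie in $D$.

\begin{theorem}\label{thmap}
Let $p_A=m$ and $p_B=m^2/2$, with $m>0$ sufficiently small. There is a
$\lambda\in\Lambda$ such that $K_\lambda$ is non-empty, lies in the interior of
$D$, and contains no periodic point. Moreover, $\lambda$ is a limit of parameters
$\lambda'$ for which $K_{\lambda'}$ is empty.
\end{theorem}

The proof occupies the next three subsections.

\subsection{Renormalization}

We first describe a class of equations that is stable under the elimination of
variables. Throughout, $\delta$ is a sufficiently small absolute constant and
$0<m\le\delta^2$. The constants implicit in $O(\cdot)$ are absolute. Subscripts
$x,y,b,c$ denote partial derivatives.

A \emph{shape of size $m$} is a pair $(k^A,k^B)$ of smooth functions on the square
$Q=[-2,2]^2$ with the following properties, for $k=k^A$ and $k=k^B$:
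\begin{itemize}
\item[(S1)] At the origin, $k_x=k_y=k_{yy}=0$ and $|k_{xx}|\le\delta$.
\item[(S2)] On $Q$, $|k_{xxx}|,|k_{yyy}|\le\delta-m$.
\item[(S3)] On $Q$, $k_{xy}>0$ and $|k_{xxy}|,|k_{xyy}|\le\delta k_{xy}$.
\item[(S4)] The numbers $p_\sigma=k^\sigma_{xy}(0)$ satisfy $p_A\le m$ and
$p_B\le\frac23m^2$.
\end{itemize}
A shape and a parameter $\lambda\in\R^3$ determine, through \eqref{eparam}, a
\emph{system} $h=(h^A,h^B)$, where
$$h^\sigma(x,y)=u_\sigma x+v_\sigma y+k^\sigma(x,y).$$
The system is admissible if $\lambda$ is. Integrating (S1)--(S3) gives, on $Q$,
\begin{equation}\label{ebasic}
\begin{aligned}
h^\sigma_{xx}&=O(\delta),& h^\sigma_{xy}&=p_\sigma(1+O(\delta)),\\
h^\sigma_x&=u_\sigma+O(\delta),\qquad&
h^\sigma_y&=v_\sigma+p_\sigma(x+O(\delta))+O(\delta y^2).
\end{aligned}
\end{equation}

An \emph{orbit} of $h$ is a bi-infinite sequence
$\ldots,x_i,y_i,x_{i+1},y_{i+1},\ldots$ in $[-2,2]$, with a symbol $\sigma_i$
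attached to each $y_i$, such that
\begin{align}
x_i^2&=h_x^{\sigma_{i-1}}(x_i,y_{i-1})+h_x^{\sigma_i}(-x_i,-y_i),\label{ex}\\
y_i^2&=h_y^{\sigma_i}(x_{i+1},y_i)+h_y^{\sigma_i}(-x_i,-y_i).\label{ey}
\end{align}
A \emph{segment} is a finite sequence of the same kind, which may begin and end
with either type of term, and which satisfies the equations at all terms but the
first and the last. Adding a multiple of $y^2$ to $h^\sigma$ does not change the
equations.

For the shape $k^\sigma=p_\sigma xy$, the equations are
$$x_i^2=u_{\sigma_{i-1}}+u_{\sigma_i}+p_{\sigma_{i-1}}y_{i-1}-p_{\sigma_i}y_i,
\qquad y_i^2=2v_{\sigma_i}+p_{\sigma_i}(x_{i+1}-x_i).$$
With $w_i=u_{\sigma_{i-1}}+p_{\sigma_{i-1}}y_{i-1}$, their solutions are exactly
the orbits $(x_i,w_i)\in D_{\sigma_i}$ of $T_\lambda$ in $K_\lambda$.

Let $h$ be admissible, and put
$$\rho=\sqrt{1+2\alpha}\in(0.989,\,1.01).$$
We will eliminate the terms $x_i$ that lie between two different symbols. As in
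MacKay's renormalization \cite{MacKay}, this is done by taking the stationary
value of a sum of generating functions. For $(b,c)\in Q$, consider the equation
\begin{equation}\label{exi}
\xi^2=h^B_x(\xi,b)+h^A_x(-\xi,-c).
\end{equation}
Its right side is $\rho^2+O(\delta)$ and has derivative $O(\delta)$ in $\xi$. So
it has exactly one solution $\xi=\xi(b,c)$ in $[-2,0]$. This solution is smooth,
and $\xi=-\rho+O(\delta)$. Define
$$g^A(b,c)=h^B(c,b),\qquad g^B(b,c)=h^B(\xi,b)-h^A(-\xi,-c)-\xi^3/3.$$
By \eqref{exi}, the last expression is stationary in $\xi$, so
\begin{equation}\label{egrad}
g^B_b=h^B_y(\xi,b),\qquad g^B_c=h^A_y(-\xi,-c).
\end{equation}
Define $s>0$ by
\begin{equation}\label{es}
s^2=g^A_b(0)-g^B_b(0)=p_B(\rho+O(\delta)).
\end{equation}
In particular $s=O(m)$. The \emph{renormalization} of $h$ is the pair of functions
$$\tilde h^\sigma(x,y)=\frac{g^\sigma(sx,sy)}{s^3}
-\frac{g^\sigma_{cc}(0)}{2s}\,y^2$$
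on $Q$. It depends continuously on $h$ in the $C^\infty$ topology.

\begin{lemma}\label{lren}
If $h$ is an admissible system of size $m$, then $\tilde h$ is a system of size
$0.9m$. Its parameter, which need not be admissible, satisfies
\begin{equation}\label{enew}
\tilde\alpha=\frac{1+\gamma}{\rho}-1+O(\delta),\qquad
\tilde\beta=1+\frac{\alpha}{sp_B},\qquad
\tilde\gamma=-1+\frac{2\rho(\beta+\rho-1)+O(\delta)}{sp_B}.
\end{equation}
\end{lemma}

\begin{proof}
In the next formulas, derivatives of $h^B$ are evaluated at $(\xi,b)$ and those of
$h^A$ at $(-\xi,-c)$. Let
$$\Delta=-2\xi+h^B_{xx}-h^A_{xx}=2\rho+O(\delta).$$
Differentiating \eqref{exi} gives $\xi_b=-h^B_{xy}/\Delta$ and
$\xi_c=h^A_{xy}/\Delta$. Then \eqref{egrad} gives
$$g^B_{bb}=h^B_{yy}-\frac{(h^B_{xy})^2}{\Delta},\qquad
g^B_{bc}=\frac{h^A_{xy}h^B_{xy}}{\Delta},\qquad
g^B_{cc}=-h^A_{yy}-\frac{(h^A_{xy})^2}{\Delta}.$$
As functions of $(b,c)$, the logarithms of $\Delta$, $h^A_{xy}$ and $h^B_{xy}$
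have gradient $O(1)$. The quantities $h^\sigma_{xy}$, $h^\sigma_{xyy}$, $\xi_b$
and $\xi_c$ are $O(m)$. Hence
$$g^B_{bbb}=h^B_{yyy}+O(m^2),\qquad g^B_{ccc}=h^A_{yyy}+O(m^2).$$
It follows that $g=g^B$ satisfies
\begin{equation}\label{eg}
|g_{bbb}|,|g_{ccc}|\le\delta-0.9m,\qquad g_{bc}>0,\qquad
|\nabla\log g_{bc}|=O(1)
\end{equation}
on all of $Q$. The same holds for $g=g^A$, directly from (S2) and (S3).

We check (S1)--(S4) for $\tilde h^\sigma$ minus its linear terms. The rescaling
leaves third derivatives unchanged, which gives (S2). It multiplies the gradient
of $\log g_{bc}$ by $s=O(\delta^2)$, which gives (S3). Since $h^B_{yy}(0)=0$ and
$h^B_{xyy}=O(p_B)$, we have $g^A_{bb}(0)=0$ and $g^B_{bb}(0)=O(p_B)$. Thus
$\tilde h^\sigma_{xx}(0)=O(p_B/s)=O(s)$. Also $\tilde h^\sigma_{yy}(0)=0$ by
definition, so (S1) holds. For (S4),
\begin{equation}\label{ep}
\tilde p_A=\frac{p_B}{s}\le1.01\sqrt{p_B}\le0.83m,\qquad
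\tilde p_B=\frac{p_Ap_B}{(2\rho+O(\delta))s}\le0.51\,p_A\tilde p_A\le0.43m^2,
\end{equation}
while $\frac23(0.9m)^2=0.54m^2$.

The linear coefficients of $\tilde h^\sigma$ are
$\tilde u_\sigma=g^\sigma_b(0)/s^2$ and $\tilde v_\sigma=g^\sigma_c(0)/s^2$. By
\eqref{es}, $\tilde u_A-\tilde u_B=1$, as \eqref{eparam} requires. By
\eqref{ebasic} and \eqref{egrad},
$$\tilde u_B=\frac{v_B}{s^2}-1,\qquad \tilde v_A=\frac{\alpha}{s^2},\qquad
\tilde v_B=\frac{p_A(\beta-1+\rho+O(\delta))}{s^2}.$$
Together with \eqref{es} and \eqref{ep}, these give \eqref{enew}.
\end{proof}

The factor 2 in \eqref{ep}, which is the derivative of $\xi^2$, is what makes the
construction work. It roughly halves the product $p_Ap_B$ at each step. The
couplings therefore decay geometrically, and the errors in (S2) are summable.

\subsection{Orbits}

\begin{lemma}\label{lorbit}
Let $h$ be an admissible system.
\begin{itemize}
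\item[(a)] In any orbit, all terms lie in $(-2,2)$ and no two consecutive symbols
are $A$. If $\lambda=(-0.01,0,0)$, there are no orbits.
\item[(b)] If $\tilde h$ is also admissible, then each orbit of $h$ induces an
orbit of $\tilde h$. The new symbols are obtained by replacing each block $BA$ by
$B$, replacing each remaining $B$ by $A$, and reversing the order. A periodic
orbit induces a periodic orbit, with one symbol per period for each old $B$.
\item[(c)] Label each pair of adjacent terms of a segment by the symbol of its
$y$ term. Each segment of $\tilde h$ induces a segment of $h$, in which a pair
labelled $A$ becomes a pair labelled $B$, and a pair labelled $B$ becomes two
pairs, one with each label.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $n_i$ be the number of $A$'s among $\sigma_{i-1}$ and $\sigma_i$. By
\eqref{ebasic}, equations \eqref{ex} and \eqref{ey} imply
\begin{align}
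x_i^2&=n_i+2\alpha+O(\delta),\label{exx}\\
(1+O(\delta))\,y_i^2&=2v_{\sigma_i}+p_{\sigma_i}(x_{i+1}-x_i+O(\delta)).\label{eyy}
\end{align}
Thus $|x_i|<1.5$ and $y_i^2=O(m)$. If $\sigma_i=A$, then since the right side of
\eqref{eyy} is non-negative,
\begin{equation}\label{ejump}
x_{i+1}-x_i\ge2-2\beta-O(\delta)>1.9.
\end{equation}
So $x_i<0<x_{i+1}$ whenever $\sigma_i=A$, and this excludes $AA$. If
$\lambda=(-0.01,0,0)$, then \eqref{exx} also excludes $n_i=0$. The symbols must
then alternate, and $|x_i|=\sqrt{0.98}+O(\delta)$ for all $i$. This contradicts
the first inequality in \eqref{ejump}.

(b) List the $y$ terms with symbol $B$, in order, as $b_j$ with $j\in\Z$. There
are two possibilities for the terms between $b_j$ and $b_{j+1}$. If there is a
single $x$ term, call it $c_j$ and put $\nu_j=A$. Otherwise there are three terms
$x,y,x$, and the middle one has symbol $A$. In this case call the middle term
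$c_j$ and put $\nu_j=B$. The first of the three terms is negative and the last is
positive, so equation \eqref{ex} at these terms says precisely that they equal
\begin{equation}\label{eouter}
\xi(b_j,c_j)\qquad\text{and}\qquad-\xi(-b_{j+1},-c_j).
\end{equation}
By \eqref{egrad} and the definition of $g^A$, the equations at the remaining terms
are
\begin{align}
b_j^2&=g_b^{\nu_j}(b_j,c_j)+g_b^{\nu_{j-1}}(-b_j,-c_{j-1}),\label{eb}\\
c_j^2&=g_c^{\nu_j}(b_j,c_j)+g_c^{\nu_j}(-b_{j+1},-c_j).\label{ec}
\end{align}
These are equations \eqref{ex} and \eqref{ey} for $\tilde h$ in the variables
\begin{equation}\label{evar}
\tilde x_i=b_{-i}/s,\qquad \tilde y_i=c_{-i-1}/s,\qquad
\tilde\sigma_i=\nu_{-i-1}.
\end{equation}

It remains to show that $|b_j|,|c_j|\le2s$. Suppose that $\sigma_i=B$. If
$\sigma_{i+1}=A$, then $x_{i+1}$ is negative, and otherwise $n_{i+1}=0$. In both
cases $x_{i+1}<0.15$. Likewise $x_i>-0.15$. Now \eqref{eyy} gives
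$b_j^2<2.5p_B<4s^2$. Next, \eqref{eg} shows that on $Q$,
$$g_c(b,c)=g_c(0)+g_{cc}(0)\,c+O(\delta c^2)+O(|b|\,g_{bc}(0)).$$
The terms linear in $c$ cancel in \eqref{ec}. Since
$g^\nu_c(0)=s^2\tilde v_\nu$ and $g^\nu_{bc}(0)=s\tilde p_\nu$, we obtain
$$(1+O(\delta))\,c_j^2=s^2\bigl(2\tilde v_{\nu_j}+O(\tilde p_{\nu_j})\bigr).$$
The right side is $O(ms^2)$ because $\tilde h$ is admissible.

(c) Reverse the substitution \eqref{evar}. Make each $b_j$ a $y$ term with symbol
$B$. If $\nu_j=A$, make $c_j$ an $x$ term. If $\nu_j=B$, make $c_j$ a $y$ term
with symbol $A$, and insert the terms \eqref{eouter} between $c_j$ and whichever
of $b_j$ and $b_{j+1}$ are present. All terms lie in $[-2,2]$. The required
equations are \eqref{exi}, \eqref{eb} and \eqref{ec}.
\end{proof}

\subsection{Choosing the parameter}

\begin{proof}[Proof of Theorem~\ref{thmap}]
Let $k_0$ be the shape $(p_Axy,\,p_Bxy)$. Fix $N\ge1$ and put
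$\lambda_N=(-0.01,0,0)$. Let $\lambda_n=(\alpha_n,\beta_n,\gamma_n)$, for
$0\le n<N$, be independent points of $\Lambda$. Inductively, let $k_{n+1}$ and
$\tilde\lambda_n$ be the shape and the parameter of the renormalization of the
system $(k_n,\lambda_n)$. By Lemma~\ref{lren}, these are defined and continuous
on the whole box $\Lambda^N$. Since $sp_B=O(m^3)$, equation \eqref{enew} shows
the following, whatever the values of the other coordinates:
\begin{itemize}
\item If $\alpha_n=\pm0.01$, then $\tilde\beta_n-\beta_{n+1}$ has the sign of
$\alpha_n$.
\item If $\beta_n=\pm0.04$, then $\tilde\gamma_n-\gamma_{n+1}$ has the sign of
$\beta_n$, because $|\rho-1|<0.011$.
\item If $\gamma_n=\pm0.04$, then $\tilde\alpha_n-\alpha_{n+1}$ has the sign of
$\gamma_n$, because $\pm\tilde\alpha_n>0.02$.
\end{itemize}
By the Poincar\'e--Miranda theorem, these $3N$ functions have a common zero in
$\Lambda^N$. Let $\lambda^{(N)}$ be its component $\lambda_0$. The first $N$
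renormalizations of $(k_0,\lambda^{(N)})$ are admissible, and the last has
parameter $(-0.01,0,0)$. By Lemma~\ref{lorbit}(a) and (b), $K_{\lambda^{(N)}}$ is
empty.

Let $\lambda$ be the limit of a subsequence of the $\lambda^{(N)}$.
Renormalization is continuous and $\Lambda$ is closed. By induction, all
successive renormalizations $h_0,h_1,\ldots$ of $h_0=(k_0,\lambda)$ are defined
and admissible.

Any two terms form a segment of $h_n$. By Lemma~\ref{lorbit}(c), this segment
induces a segment of $h_0$, and the lengths of these segments grow with $n$ like
the Fibonacci numbers. By compactness $h_0$ has an orbit, so
$K_\lambda\ne\emptyset$. By Lemma~\ref{lorbit}(a), $K_\lambda$ lies in the
interior of $D$.

Suppose that some $h_n$ has a periodic orbit, and choose $n$ and the orbit so that
the period is least. The symbols are not all $A$, by Lemma~\ref{lorbit}(a). They
are not all $B$, for then the symbols of the induced orbit of $h_{n+1}$ would all
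be $A$. So the induced orbit has a strictly smaller period, a contradiction.
\end{proof}

\subsection{The plug}

Regard $\R^{2n-1}$ as the hyperplane $e=0$ in $\R^{2n-2}\times\R^2$. Its
characteristics are the vertical lines, parameterized by $\tau$. A
\emph{Hamiltonian plug} is a smooth embedding $\iota:\R^{2n-1}\to\R^{2n}$ that is
the inclusion outside a compact set, and such that $\iota^*\Omega_0$ is the flux
form of a plug on the product of a large ball and a large interval. In particular
this plug is transversely analytic and untwisted.

\begin{lemma}\label{lplug}
For $n=2$ there is a Hamiltonian plug without closed leaves.
\end{lemma}

\begin{proof}
\emph{Suspension.} Take $\lambda$ from Theorem~\ref{thmap}. An area- and
orientation-preserving embedding of two disjoint closed disks extends to a
compactly supported Hamiltonian diffeomorphism of the plane. So there is a smooth
function $H$ on $\R^2\times\R/\Z$ such that the kernel of
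$$\omega=dx\wedge dw+dH\wedge dt$$
has return map $T_\lambda$ near $D\times\{0\}$. We parameterize its leaves by $t$
and call this the flow of $H$. For $\lambda'$ near $\lambda$, the map
$T_\lambda^{-1}T_{\lambda'}$ is close to the identity near $D$. By cutting off its
generating function, we realize $T_{\lambda'}$ in the same way by a function
$H_{\lambda'}$, with $H_{\lambda'}\to H$ smoothly as $\lambda'\to\lambda$.

The union $K$ of the leaves through $K_\lambda\times\{0\}$ is a compact, isolated
invariant set without closed leaves. Near $K$ the foliation is transversely
analytic. Its charts are the projections along leaves to the plane $t=0$, and they
differ by $T_\lambda^{\pm1}$.

\emph{The block.} Every neighborhood of a compact isolated invariant set of a
smooth flow contains an isolating block \cite{CE,WY}. In the form given in
\cite{WY}, this is a compact manifold with corners that is a neighborhood of the
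set and contains no other complete trajectories. Its boundary consists of an entry
surface and an exit surface, which are transverse to the flow and meet along their
common boundary. Take a block for $K$ on which the foliation is transversely
analytic, and which meets $t=0$ only in the interior of $D$. Delete the short leaves
that start in a thin collar of the boundary of the entry surface, and keep one
component $N$ that meets $K$. Then $\d N$ consists of an entry surface $F$, an exit
surface $F_+$, and annuli made of leaves from $\d F$ to $\d F_+$. As a transversal,
$F$ has an analytic structure and an analytic area form $\omega_F$. We choose the
collar so that $\d F$ is analytic.

\emph{The block is a product.} Let $\chi$ be a smooth function supported in the
interior of $N$ and equal to 1 near $K\cap N$. Choose $\lambda'$ close to $\lambda$
with $K_{\lambda'}=\emptyset$, and put $H'=H+\chi\,(H_{\lambda'}-H)$. By
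compactness, if $\lambda'$ is close enough, every complete trajectory of $H'$ in
$N$ lies in the interior of the set $\chi=1$. It would then give a point of
$K_{\lambda'}$, so there is none. No half-trajectory stays in $N$ either, since its
limit set would contain a complete one. Hence all trajectories of $H'$ in $N$ run
from $F$ to $F_+$.

The flow of $H'$ therefore gives coordinates
$$N=\{(q,\tau):q\in F,\ 0\le\tau\le\ell(q)\},$$
in which its flux form is $\omega_F$. In these coordinates $dt=d\tau+\eta$, where
$\eta=dt|_F$ is closed, and
\begin{equation}\label{eomega}
\omega=\omega_F+dG\wedge(d\tau+\eta).
\end{equation}
Here $G=H-H'$ is supported in the interior of $N$. The surface $F$ is connected,
and $\d F\ne\emptyset$ because $\omega$ is exact. Some leaf of $\omega$ enters $N$
and never exits. Otherwise the leaves that start on $F$ would sweep out a compact,
open subset of $N$ that misses $K$.

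\emph{Embedding.} Near each component of $\d F$, choose analytic coordinates with
$\omega_F=dr\wedge d\theta$, and attach a half-infinite cylinder. Call the
resulting open analytic surface $(\hat F,\omega_F)$. Extend $\eta$ to a smooth
closed form that is a constant multiple of $d\theta$ far out on each cylinder. The
vector field $Z$ with $\iota_Z\omega_F=\eta$ is then complete. Its flow $\Phi_e$
preserves $\omega_F$ and $\eta$, so the map $(q,e)\mapsto\Phi_e(q)$ pulls
$\omega_F$ back to $\omega_F+de\wedge\eta$. Extend $G$ by zero to
$\hat F\times\R$, and translate $\tau$ so that $N$ lies in $\tau<0$. The embedding
$$(q,\tau)\mapsto\bigl(\Phi_{G(q,\tau)}(q),\ \tau,\ G(q,\tau)\bigr)
\in\hat F\times\R^2$$
pulls $\omega_F+de\wedge d\tau$ back to the form \eqref{eomega}.

Outside $N$ the leaves are vertical. We extend the transverse analytic structure
of $N$ by using the projection to $\hat F$ below and beside $N$, and the projection
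to $F_+$ above $N$. These choices agree near $\d F\times\R$, because $G$ vanishes
along the whole of each leaf there.

\emph{The mirror image.} We finish with Wilson's mirror-image construction
\cite{Wilson}, in the symplectic form used in \cite{GG}. Let $S$ be the union of
the part $\tau\le0$ of our hypersurface and its image under the symplectic
involution $(q,\tau,e)\mapsto(q,-\tau,-e)$. Near $\tau=0$ the hypersurface is $e=0$
and its transverse structure does not depend on $\tau$. So the involution extends
this structure to all of $S$. Outside a compact set, $S$ and its transverse
structure agree with $\hat F\times\R\times\{0\}$.

A leaf that comes from below and reaches $\tau=0$ is invariant under the
involution, so it ends on the vertical line on which it began. Some leaf from below
is stopped in $N$. A closed leaf would have to lie in $N$ or in its mirror image,
so there is none.

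Choose a compact domain $F_1\subset\hat F$ and a number $L$ such that $S$ differs
from $e=0$ only in the interior of $F_1\times[-L,L]^2$. Let $J$ be the embedding of
this set given by Lemma~\ref{lbridge}. It preserves $e$, so within its image we
can replace the hyperplane $e=0$ by the image of $S$. Since $j_0$ is analytic, this
is an insertion in the sense of Section~\ref{splugs}, into the vertical foliation
of $\R^3$. The result is a Hamiltonian plug without closed leaves.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmain}]
The non-compact case was treated in Section~\ref{sprelim}. If $M$ is closed, take
the foliation of Lemma~\ref{lfinite}. Insert a small copy of the plug of
Lemma~\ref{lplug} across each closed leaf, so that the leaf meets the stopped set.
The plugs are untwisted, so we obtain a transversely analytic foliation of $M$
itself, and it has no closed leaves. Apply Lemma~\ref{lstraight}.
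\end{proof}

\section{Hamiltonian flows}\label{sham}

In higher dimensions an irrational torus can take the place of $K$, as in
\cite{Wilson,Herman,Kerman}.

\begin{lemma}\label{lhigh}
For $n\ge3$ there is a Hamiltonian plug without closed leaves.
\end{lemma}

\begin{proof}
Take analytic action-angle coordinates $(I,\theta)$ near a Lagrangian torus $I=0$
in $\R^{2n-2}$, and let $a\in\R^{n-1}$ have rationally independent entries. Let
$\chi=\chi_1(I)\chi_2(\tau)$ be a product of bump functions that have values in
$[0,1]$, have small support, and equal 1 near 0. Consider the zero set of
$$\Psi=(1-\chi)e+\chi\cdot\bigl(e(e^2+\tau^2+|I|^2)+a\cdot I\bigr).$$
We have $\d\Psi/\d e>0$ except on the torus $I=0$, $\tau=e=0$, where
$d\Psi=a\cdot dI$. So the zero set is a smooth hypersurface, equal to $e=0$ outside
a compact set. Adding $\epsilon\chi e$ to $\Psi$, with $\epsilon>0$, isotopes it to
a smooth graph. The characteristic flow is an irrational linear flow on the torus,
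and $\tau$ is strictly monotone along all other leaves. Thus no leaf is closed. The
leaves with $I=0$ and $\tau<0$ are stopped.

The coordinate $I$ is constant on leaves, and all leaves with $I\ne0$ pass through.
On these leaves we use the transverse structure pulled back from the bottom. For
small $|I|$, the function $\Psi$ is a polynomial in $(I,e)$ whose coefficients are
smooth in $\tau$, and it is analytic near the torus. So the holonomy between the
slices $\tau=\mathrm{const}$ is analytic there, and the transverse structure extends
over $I=0$. Translate the construction into $\tau<0$ and add the mirror image, as in
Lemma~\ref{lplug}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thham}]
Start with an irrational ellipsoid, which has $n$ closed characteristics. Near one
point of each, choose analytic Darboux coordinates in which the ellipsoid is $e=0$.
Shrink the plug of Lemma~\ref{lplug} or Lemma~\ref{lhigh} by a homothety, and place
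it so that it stops the closed characteristic. This gives a smooth embedding
$\iota:S^{2n-1}\to\R^{2n}$ whose characteristic foliation is transversely analytic
and has no closed leaves. By Lemma~\ref{lstraight}, we may reparameterize $\iota$
so that $\omega=\iota^*\Omega_0$ is analytic.

Let $\zeta$ be an analytic 1-form on the sphere that is positive on the leaves. Then
$\omega+d(e\zeta)$ is an analytic symplectic form on
$S^{2n-1}\times(-\epsilon,\epsilon)$ for small $\epsilon$. The germ of a symplectic
manifold along a cooriented hypersurface is determined by the restriction of the
symplectic form \cite{Gotay}. So, after decreasing $\epsilon$, the map $\iota$
extends to a smooth symplectic embedding of this collar. By Lemma~\ref{lapprox}, it
can be approximated near $e=0$ by an analytic symplectic embedding. The image
$\Sigma$ of $S^{2n-1}\times\{0\}$ is an analytic hypersurface on which $\Omega_0$
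restricts to a copy of $\omega$. Thus $\Sigma$ has no closed characteristics.

Finally, $H^1(\R^{2n};\Z/2)=0$, so by Cartan's Theorem~B \cite{Cartan} the local
analytic equations of $\Sigma$ can be patched to a global one, $f=0$, with
$df\ne0$ on $\Sigma$. Multiplying $f$ by a positive analytic function of
sufficiently rapid growth makes it proper.
\end{proof}

\end{document}
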